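\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}

\title[Solenoidal fields in unbounded domains]{The two spaces of solenoidal fields\\ in arbitrary unbounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the quotient of the divergence-free fields in $W^{1,p}_0(\Omega)$, or in its homogeneous version, by the closure of the solenoidal test fields. For every open $\Omega\subset\R^n$ and $1<p<\infty$, it is isomorphic to the space of finite energy flows, modulo cycles, on an explicit electrical network. This solves a problem of Heywood, Ladyzhenskaya and Solonnikov, which had been understood for domains with outlets of special form. The quotient is a bi-Lipschitz invariant of $\Omega$. In the homogeneous norm it vanishes when the volume of $\Omega$ grows at most like $r^{np/(np-n+1)}$, and this exponent is sharp. In the inhomogeneous norm it vanishes for every periodic open set.
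\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $1<p<\infty$, $q=p/(p-1)$. For $\mu\in\{0,1\}$, let $X$ be the completion of $C_0^\infty(\Omega;\R^n)$ in the norm $\|u\|=(\int|\nabla u|^p+\mu|u|^p)^{1/p}$. There are two natural spaces of solenoidal fields,
\[
\widehat J=\{u\in X:\dv u=0\},\qquad
J=\overline{\{u\in C_0^\infty(\Omega;\R^n):\dv u=0\}}^{\,X}.
\]
For $p=2$, the space $\widehat J\ominus J$ consists of the finite energy solutions of $\mu u-\Delta u+\nabla\pi=0$, $\dv u=0$, with zero boundary values. Thus the Stokes problem has uniqueness exactly when $J=\widehat J$.

Heywood \cite{H} discovered that $J\ne\widehat J$ for two half-spaces joined by an aperture. Ladyzhenskaya and Solonnikov \cite{LS} took up the problem of finding the domains for which the two spaces coincide, in both norms, and gave domains where $\widehat J/J$ has finite positive dimension. Domains with outlets to infinity of prescribed shape were then studied by Solonnikov--Pileckas \cite{SP}, Kapitanskii--Pileckas \cite{KP} and Maslennikova--Bogovskii \cite{MB}; see \cite[Chapter III]{G} for an account. In such domains the quotient is described by the fluxes through the wide outlets. Bounded planar sets with rough boundary were recently considered by Del Nin and Wu \cite{DW}.

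To our knowledge, no description of $\widehat J/J$ is available for a general unbounded domain, which need not have identifiable outlets. We give one here. Section \ref{s:pre} attaches to $\Omega$ a network, using only the capacity of $\R^n\setminus\Omega$ in dyadic cubes. Its vertices $V$ index a partition of $\Omega$ into \emph{chambers} $C_V$, and a field $u$ has a flux $\Theta u(e)$ along each edge $e$. Write $Z$ for the flows of finite $p$-energy that obey Kirchhoff's law, and $Z_0$ for the closed span of the finite cycles.

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^n$ be any open set, $1<p<\infty$ and $\mu\in\{0,1\}$. The flux map $\Theta$ induces an isomorphism of $\widehat J/J$ onto $Z/Z_0$, and
\[
\dist(u,J)\approx\dist(\Theta u,Z_0),\qquad u\in\widehat J,
\]
with constants independent of $\Omega$. For $p=2$, the finite energy solutions of the homogeneous Stokes problem form a space isomorphic to the harmonic functions of finite energy on the network, modulo locally constant functions.
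\end{theorem}

Two natural routes to this result are blocked. The classical one cuts off a field and repairs its divergence with Bogovskii's operator \cite{B}, but the divergence equation can be unsolvable in a rough domain \cite{JKK}. One could instead use weighted estimates along chains of Whitney cubes, as in \cite{DMRT}. However, the distance to the boundary is the wrong length scale. Removing a discrete set changes it arbitrarily, and does not change $X$ when $p\le n$.

Theorem \ref{t:main} rests on two estimates. For a function $f$ on the vertices, let $\pi_f$ equal $f(V)$ on $C_V$. Let $df$ be the gradient of $f$ on the network and $\E(f)$ its $q$-energy.

\begin{theorem}\label{t:flux}
The map $\Theta$ is bounded from $X$ to the flows of finite $p$-energy. For every $f$ and every $u\in C_0^\infty(\Omega;\R^n)$,
\begin{equation}\label{e:parts}
\int_\Omega\pi_f\dv u=\langle df,\Theta u\rangle .
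\end{equation}
\end{theorem}

This is a Hardy inequality, which we prove on the dyadic tree. The second estimate replaces the Ne\v cas inequality. For $\pi\in L^q_{\rm loc}(\Omega)$ put
\[
\|\nabla\pi\|_*=\sup\Big\{\int_\Omega\pi\dv u:\ u\in C_0^\infty(\Omega;\R^n),\ \|u\|\le1\Big\}.
\]

\begin{theorem}\label{t:pressure}
If $\|\nabla\pi\|_*<\infty$, then $\pi=\pi_0+\pi_f$ with
$\|\pi_0\|_{L^q(\Omega)}+\E(f)^{1/q}\lesssim\|\nabla\pi\|_*$.
\end{theorem}

The idea is to measure $\pi$ by its oscillation about medians, on those cubes in which the complement of $\Omega$ has small capacity. We test with fields that are switched off near the complement by a matrix-valued cutoff. Each component of the field is cut off by a function stretched in the direction of that component, and this makes the resulting divergence small.

The network is not merely a restatement of the problem. It gives the following properties of the quotient, again with no assumption on $\partial\Omega$.

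\begin{theorem}\label{t:prop}
Let $1<p<\infty$.
\begin{itemize}
\item[(1)] If $\Psi$ is a bi-Lipschitz map of $\R^n$ onto itself, then the spaces $\widehat J/J$ of $\Omega$ and of $\Psi(\Omega)$ are isomorphic, for $\mu=0$ and for $\mu=1$.
\item[(2)] Let $\mu=0$ and $\alpha=np/(np-n+1)$. If $|\Omega\cap B(0,r)|=O(r^\alpha)$ as $r\to\infty$, then $J=\widehat J$. This fails for every larger exponent.
\end{itemize}
\end{theorem}

\begin{remark}
Part (1) is not a change of variables, since the Piola transform of a bi-Lipschitz map does not preserve $W^{1,p}$. In part (2), the exponent for $n=3$, $p=2$ is $3/2$. Bounded sets, for which the equality $J=\widehat J$ is recorded as open in \cite{DW}, are a degenerate case of it.
\end{remark}

Section \ref{s:pre} constructs the network. Theorems \ref{t:main}, \ref{t:flux} and \ref{t:pressure} are proved in Section \ref{s:proof}, and Theorem \ref{t:prop} in Section \ref{s:prop}. The final section treats periodic sets.

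Implied constants depend on $n$, $p$ and the threshold $\tau$ fixed below, unless more is indicated. We write $\av h_E$ for the mean of $h$ over $E$ and $\M$ for the Hardy--Littlewood maximal operator. Functions on $\Omega$ are extended by zero.

\section{Preliminaries}\label{s:pre}

Fix a dyadic grid of half-open cubes that contains $[0,1)^n$, and in which every bounded set lies in some cube. Fix dyadic cubes $S_K\uparrow\R^n$. A cube $Q$ has side $\ell(Q)$, parent $\widehat Q$, and descendants $\ch_k(Q)$ of generation $k$. Two cubes are \emph{adjacent} if they have the same size and share a face. Put $w(Q)=\ell(Q)^{n-p}$ and $F=\R^n\setminus\Omega$.

We use the dyadic model of $p$-capacity, whose recursive form is well known; see \cite{ARSW} and the references there. No comparison with the usual capacity is needed.

\begin{definition}\label{d:cap}
At \emph{level} $K\in\mathbb N$, the cubes of side $2^{-K}$ are called leaves. A leaf is \emph{occupied} if its closure meets $F$. Put $\kappa_K(Q)=w(Q)$ if $Q$ lies in an occupied leaf, and $\kappa_K(Q)=0$ if it lies in another leaf. For larger cubes put
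\[
\kappa_K(Q)=\min_{0\le t\le1}\Big(t^pw(Q)+(1-t)^p\sum_{R\in\ch_1(Q)}\kappa_K(R)\Big).
\]
\end{definition}

For $\ell(Q)\ge2^{-K}$, this is the minimum of $\sum a_R^pw(R)$ over \emph{admissible} sequences. These are the sequences $a_R\ge0$, indexed by $R\subset Q$ with $\ell(R)\ge2^{-K}$, whose sum along each chain from $Q$ to an occupied leaf is at least one. Hence $\kappa_K(Q)$ has a limit $\kappa(Q)$, and $\kappa\le\kappa_K$. Define $t_K,t\in[0,1]$ by $\kappa_K=t_K^{p-1}w$ and $\kappa=t^{p-1}w$.

In computations at a fixed level we drop the subscript $K$. The minimum in Definition \ref{d:cap} is attained at $t(Q)$, and
\begin{equation}\label{e:rec}
(1-t(Q))^{p-1}\sum_{R\in\ch_1(Q)}\kappa(R)\le\kappa(Q)
\end{equation}
for every $Q$, with equality if $\ell(Q)>2^{-K}$. For $R\subset S$ put
\[
z_R^S=\prod_{R\subsetneq R'\subset S}(1-t(R')),\qquad a^S_R=t(R)z^S_R .
\]
Only finitely many $a_R^S$ are nonzero. From \eqref{e:rec} and induction,
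\begin{gather}
\sum_{R\subset R'\subset S}a^S_{R'}=1-(1-t(R))z^S_R\ge t(R),\qquad
\sum_{R\subset S}(a_R^S)^pw(R)\le\kappa(S),\label{e:path}\\
\sum_{R\in\mathcal R}(a_R^S)^{p-1}w(R)=\sum_{R\in\mathcal R}(z^S_R)^{p-1}\kappa(R)\le\kappa(S),\label{e:mass}
\end{gather}
where $\mathcal R$ is any disjoint family of subcubes of $S$.

Fix $0<\tau\le\tau_0$, where $\tau_0=\tau_0(n,p)\le1/2$ is chosen in the proof of Theorem \ref{t:pressure}.

\begin{definition}
A cube $Q$ is \emph{thin} if $t(Q)<\tau$ and, in case $\mu=1$, also $\ell(Q)\le1$. Otherwise it is \emph{thick}. For thin $Q$, let $A(Q)$ be the set of $x\in Q\cap\Omega$ such that all dyadic $R$ with $x\in R\subset Q$ are thin.

The same words are used at level $K$, with $t_K$ in place of $t$, and with the extra requirement that thin cubes lie in $S_K$.
\end{definition}

A cube that is thin at some level is thin, and a thin cube is thin at all large levels. For thin $Q$, at any level and in the limit,
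\begin{equation}\label{e:acc}
|Q\setminus A(Q)|\le\tfrac12\,(t(Q)/\tau)^{p-1}|Q|\le\tfrac12|Q| .
\end{equation}
Indeed, at level $K$ the set $Q\setminus A(Q)$ is the union of the maximal thick subcubes $R$. If $R\in\ch_j(Q)$ is one of them, then $j\ge1$, $z^Q_R\ge2^{-j}$ and $\kappa(R)\ge\tau^{p-1}w(R)$. So $|R|/|Q|\le2^{-j}\tau^{1-p}(z_R^Q)^{p-1}\kappa(R)/w(Q)$, and \eqref{e:mass} applies. The limit case follows, since $A(Q)$ contains its level $K$ version.

A \emph{top} is a thin cube with a thick parent. For thin $Q$, let $Q^*$ be the top reached by passing to parents for as long as they are thin. If all ancestors of $Q$ are thin, put $Q^*=\infty$.

\begin{definition}
The \emph{vertices} of the network are the tops, together with $\infty$ if it occurs. The \emph{chamber} $C_V$ is the set of $x\in\Omega$ with $Q^*=V$ for all small $Q\ni x$. An \emph{edge} is a pair $e=(Q,Q')$ of adjacent thin cubes, ordered along the coordinate axis, of which at least one is a top. It joins $Q^*$ to $(Q')^*$ and has conductance $|e|=|Q|$.
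\end{definition}

The chambers partition $\Omega$. For a top $V$ we have $C_V=A(V)$, so $|C_V|\ge|V|/2$. If $\infty$ occurs, then $|C_\infty|=\infty$. Thus the tops are \emph{sparse}: they have disjoint subsets of comparable measure. The edges at a top $V$ consist of cubes in $3V$, and each top belongs to at most $2n$ edges. Therefore
\begin{equation}\label{e:deg}
\sum_{e\text{ at }V}|e|\lesssim|V| .
\end{equation}

Given adjacent thin cubes $Q,Q'$, replace them by their parents for as long as these are distinct and thin. The process stops at an edge or at two children of a thin cube. Hence
\begin{equation}\label{e:climb}
Q^*=(Q')^*,\ \text{ or these are the ends of an edge whose cubes contain $Q$ and $Q'$.}
\end{equation}

\begin{definition}
For $e=(Q,Q')$, let $\Gamma_e$ be the set of points $x\in\Omega$ on the common face such that all dyadic subcubes of $Q$ and $Q'$ touching $x$ are thin. For a test field $u$ put $\Theta u(e)=\int_{\Gamma_e}u\cdot\mathbf n$, where the unit normal $\mathbf n$ points from $Q$ to $Q'$. For functions $f$ on vertices and $\theta$ on edges, put $df(e)=f(Q^*)-f((Q')^*)$ and
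\[
\E(f)=\sum_e|df(e)|^q|e|,\qquad\|\theta\|^p=\sum_e|\theta(e)|^p|e|^{1-p},\qquad
\langle df,\theta\rangle=\sum_e df(e)\theta(e).
\]
The space $Z$ consists of the $\theta$ with $\|\theta\|<\infty$ and $\langle d\one_V,\theta\rangle=0$ for every top $V$. The space $Z_0$ is the closure of the finitely supported elements of $Z$, that is, the closed span of the finite cycles.
\end{definition}

Let $\mathfrak D=\{df:\E(f)<\infty\}$, and let $\mathfrak D_0$ be the closed span of the $d\one_V$ over all tops $V$. As usual for networks \cite{So}, $Z_0^\perp=\mathfrak D$ and $Z^\perp=\mathfrak D_0$. So $Z=Z_0$ exactly when $\mathfrak D=\mathfrak D_0$. For $p=2$, the space $Z\ominus Z_0$ consists of the flows $|e|\,df(e)$ where $f$ has finite energy and is harmonic at every top. This is the meaning of ``harmonic'' in Theorem \ref{t:main}. By \eqref{e:deg},
\begin{equation}\label{e:D0}
h(\infty)=0\ \text{ and }\ \sum_{V\text{ top}}|h(V)|^q|V|<\infty\quad\Longrightarrow\quad dh\in\mathfrak D_0 .
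\end{equation}

\section{Proof of the main result: Theorem \ref{t:main}}\label{s:proof}

We first deduce Theorem \ref{t:main} from Theorems \ref{t:flux} and \ref{t:pressure}, and then prove those two theorems.

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $f=\one_V$ in \eqref{e:parts}, with $V$ a top. By continuity, $\Theta\widehat J\subset Z$. A test field has finitely supported flux, so $\Theta J\subset Z_0$. Thus $\Theta$ induces a bounded map $\widehat J/J\to Z/Z_0$.

Let $u\in\widehat J$. Choose $\mathcal L\in X^*$ of norm at most one, vanishing on $J$, with $\mathcal L(u)=\dist(u,J)$. By de Rham's theorem \cite[\S III.5]{G}, there is $\pi\in L^q_{\rm loc}(\Omega)$ with $\mathcal L(v)=\int\pi\dv v$ for all test fields $v$. Theorems \ref{t:pressure} and \ref{t:flux} give
\[
\mathcal L(v)=\int\pi_0\dv v+\langle df,\Theta v\rangle,\qquad\E(f)\lesssim1,
\]
first for test fields and then for all $v\in X$. Since $df$ annihilates $Z_0$, we get $\dist(u,J)=\langle df,\Theta u\rangle\lesssim\dist(\Theta u,Z_0)$.

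It remains to see that the induced map has dense range. Suppose that $df\in\mathfrak D$ annihilates $\Theta\widehat J$. Then $\Theta^*df$ vanishes on $\ker\dv$. As $X$ is reflexive, $\Theta^*df$ lies in the norm closure of $\dv^*(L^q)$. So there are $g_k\in L^q$ with $\|\nabla(\pi_f-g_k)\|_*\to0$. By Theorem \ref{t:pressure}, there are $f_k$ with $\E(f_k)\to0$ and $\pi_{f-f_k}\in L^q$. By \eqref{e:D0}, $d(f-f_k)\in\mathfrak D_0$. Hence $df\in\mathfrak D_0$, and $df$ annihilates $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:flux}]
Let $u$ be a test field. Near its support, all cubes of some small size lie in $\Omega$ and are thin, along with their subcubes. The function $\pi_f$ is constant on each of them. By the process leading to \eqref{e:climb}, a face between two such cubes lies in at most one $\Gamma_e$, up to a null set. The jump of $\pi_f$ across the face is then $df(e)$, and it is zero if there is no such $e$. So $\Theta u$ is finitely supported, and \eqref{e:parts} is the divergence theorem.

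Put $h=|\nabla u|$. If $Q$ is a top in the edge $e$, the trace and Poincar\'e inequalities give
\[
|\Theta u(e)|^p|e|^{1-p}\lesssim w(\widehat Q)\,|\av u_{\widehat Q}|^p+|Q|\,\inf_Q(\M h)^p .
\]
By sparseness, the last terms sum to $O(\|h\|_p^p)$. If $\mu=1$, the parents of side $2$ contribute $O(\|u\|_p^p)$. All other parents have $t\ge\tau$.

Choose a cube $S$ containing the finitely many relevant parents. Work at a level so large that they are larger than the leaves and $u$ vanishes on the occupied leaves. Form the principal cubes of $h$ in $S$: start with $S$, and below a principal cube $P$ select the maximal cubes on which the mean of $h$ exceeds $2\av h_P$. They are sparse. Put $U(P)=\ell(P)\av h_P$ for principal $P$ and $U=0$ otherwise, so that $\sum U^pw\lesssim\|h\|_p^p$.

For $Q\subset S$ containing an occupied leaf, let $W(Q)$ be the least sum of $U$ along a chain from $Q$ to an occupied leaf. Telescope the means of $u$ along that chain, and sum a geometric series between consecutive principal cubes. This gives
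\[
|\av u_Q|\lesssim\ell(Q)\inf_Q\M h+W(Q).
\]
The first term is again handled by sparseness of the tops. It thus suffices to prove that $\sum_{t(Q)\ge\tau}\kappa(Q)W(Q)^p\lesssim\sum U^pw$.

Put $Y(Q)=\sum_{R\in\ch_1(Q)}\kappa(R)W(R)^p$, with $Y=0$ on leaves. Each child containing an occupied leaf has $W(R)\ge W(Q)-U(Q)$. Convexity gives
$W^p\le(t/2)^{1-p}U^p+(1-t/2)^{1-p}(W-U)^p$, where $t=t(Q)$. Using the equality in \eqref{e:rec}, we obtain
\begin{equation}\label{e:bell}
\kappa(Q)W(Q)^p\le2^{p-1}w(Q)U(Q)^p+\Big(\frac{1-t}{1-t/2}\Big)^{p-1}Y(Q).
\end{equation}
This also holds for leaves. Sum over $Q$ and use $\sum Y\le\sum\kappa W^p$. The coefficient of $Y(Q)$ is at most one, and is bounded away from one when $t\ge\tau$. Hence $\sum_{t\ge\tau}Y\lesssim\sum U^pw$, and \eqref{e:bell} finishes the proof.
\end{proof}

Theorem \ref{t:pressure} needs two lemmas. The first adapts the local sharp maximal function of Str\"omberg \cite{St} and the stopping time argument of Lerner \cite{L} to thin cubes.

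A \emph{thin box} is a thin cube or the union of two adjacent thin cubes. Put $\lambda=2^{-n-4}$, let $\pi_Q$ be a median of $\pi$ on $Q$, and define
\begin{gather*}
\omega(P)=\min\big\{s\ge0:\ |\{x\in P:|\pi-c|>s\}|\le\lambda|P|\text{ for some }c\in\R\big\},\\
M^\sharp\pi(x)=\sup_{\text{thin boxes }P\ni x}\omega(P),\qquad
H(x)=\sup_{Q:\,x\in A(Q)}|\pi(x)-\pi_Q| .
\end{gather*}

\begin{lemma}\label{l:osc}
At any level and in the limit, $\|H\|_q\lesssim\|M^\sharp\pi\|_q$. In the limit, if $M^\sharp\pi\in L^q$, then $\pi=\pi_0+\pi_f$ with $\|\pi_0\|_q+\E(f)^{1/q}\lesssim\|M^\sharp\pi\|_q$.
\end{lemma}

\begin{proof}
For a thin cube $Q$, let $c_Q$ be an optimal constant for $\omega(Q)$, and let $E=\{x\in Q:|\pi-c_Q|>\omega(Q)\}$. The stopping cubes of $Q$ are the maximal $R\subset Q$ with $|E\cap R|>2^{-n-2}|R|$. They cover at most a quarter of $Q$, and they cover $E$ almost everywhere. If $S\subset Q$ is not strictly inside a stopping cube, then $|E\cap S|\le|S|/4$, so $|\pi_S-c_Q|\le\omega(Q)$.

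Start from a thin cube $V$, and iterate on those stopping cubes that are joined to $V$ through thin cubes. This produces a family $\mathcal S$. The sets $A(Q)$ with the stopping cubes of $Q$ removed, $Q\in\mathcal S$, are disjoint subsets of $A(V)$. They have measure at least $|Q|/4$, by \eqref{e:acc}. Telescoping gives, for almost every $x\in A(V)$,
\[
\sup_{x\in S\subset V}|\pi(x)-\pi_S|\lesssim\sum_{Q\in\mathcal S}\omega(Q)\one_Q(x).
\]
By sparseness, the $q$-th power of the $L^q$ norm of this sum is at most $C\sum_{\mathcal S}\omega(Q)^q|Q|\lesssim\int_{A(V)}(M^\sharp\pi)^q$. Sum over the tops $V$. For $C_\infty$, let $V$ increase through cubes with $V^*=\infty$. This proves the first claim.

Put $f(V)=\pi_V$ for tops. Let $f(\infty)$ be the limit of $\pi_Q$ as $Q$ increases with $Q^*=\infty$. It exists because $|\pi_Q-\pi_{\widehat Q}|\le2\omega(\widehat Q)\le2|\widehat Q|^{-1/q}\|M^\sharp\pi\|_q$. Then $|\pi-\pi_f|\le H$. Moreover $|\pi_Q-f(Q^*)|\le2H$ on $A(Q)$, and $|\pi_Q-\pi_{Q'}|\le2\omega(Q\cup Q')$ for an edge $e=(Q,Q')$. So $|df(e)|\lesssim\av{M^\sharp\pi+H}_{Q\cup Q'}$. Sparseness of the tops and the maximal theorem bound $\E(f)$.
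\end{proof}

The second lemma says that spreading out capacitary potentials decreases their norm. Put $\delta=\min(p-1,q-1)$. For $L=2^m$, let $R^L$ be the ball concentric with $R$ of radius $4nL\ell(R)$.

\begin{lemma}\label{l:pot}
Work at a fixed level. For every cube $T$ and $k\ge0$,
\begin{equation}\label{e:one}
\sum_{R\in\ch_k(T)}a^T_R\,\ell(R)^{n-1}\le2^{1-\delta k}\,t(T)^{1/q}\,\ell(T)^{n-1}.
\end{equation}
Let $c_S\ge0$ be supported on finitely many thin cubes, and put $D=\sum_Sc_S\ell(S)^{-1}\one_S$. If $0\le m\le i$, then
\begin{equation}\label{e:many}
\Big\|\sum_Sc_S\sum_{k\ge i}\ \sum_{R\in\ch_k(S)}\frac{a_R^S}{\ell(R)}\,L^{-n}\one_{R^L}\Big\|_p\lesssim L^{-\delta}\|D\|_p .
\end{equation}
\end{lemma}

\begin{proof}
Put $g_R=a_R^T/\ell(R)$, and write $\av\cdot_{T,k}$ for the mean over $\ch_k(T)$. By \eqref{e:mass}, $\av{g^{p-1}}_{T,k}\le2^{-k}g_T^{p-1}$. Use Jensen's inequality if $p\ge2$, and H\"older's inequality $\av g\le\av{g^{p-1}}^{p-1}\av{g^p}^{2-p}$ if $p<2$. In both cases
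\begin{equation}\label{e:decay}
\av g_{T,k}\le2^{-\delta k}\big(g_T+\av{g^p}_{T,k}^{1/p}\big).
\end{equation}
Since $\av{g^p}_{T,k}\le\kappa(T)/|T|$ by \eqref{e:path}, this gives \eqref{e:one}.

Next put $y_R=\sum_{S\supset R}c_Sz_R^S$, so that $y_R-c_R=(1-t(\widehat R))y_{\widehat R}$. By \eqref{e:rec}, $\sum\kappa(y-c)^p\le\sum(1-t)\kappa y^p$, and these sums have finitely many nonzero terms. Hence
\[
\sum w(ty)^p=\sum t\kappa y^p\le\sum\kappa\big(y^p-(y-c)^p\big)\le p\sum w(ty)^{p-1}c .
\]
Put $G_R=t(R)y_R/\ell(R)$. H\"older's inequality gives
\begin{equation}\label{e:hardy}
\sum_RG_R^p|R|\le p^p\sum_Sc_S^pw(S)\le p^p\|D\|_p^p .
\end{equation}

Write the function in \eqref{e:many} as $\sum_R\gamma_RL^{-n}\one_{R^L}$. Let $R^{(m)}$ be the $m$-th ancestor of $R$, and put $N(T)=|T|^{-1}\sum_{R^{(m)}\subset T}\gamma_R|R|$. For $h\ge0$ in $L^q$, decomposing the level sets of $\M h$ into maximal dyadic cubes gives
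\[
\sum_R\gamma_RL^{-n}\int_{R^L}h\lesssim\sum_R\gamma_R|R|\inf_{R^{(m)}}\M h\le\int\M h(x)\,\sup_{T\ni x}N(T)\,dx .
\]
The cubes $S\subsetneq T$ contribute at most $C2^{-\delta i}\av D_T$ to $N(T)$, by \eqref{e:one}. For $R\subset T$, we have $\sum_{S\supset T}c_Sa^S_R=y_Ta^T_R\le\ell(R)G_R$. So by \eqref{e:decay}, the cubes $S\supset T$ contribute at most
\[
\sum_{k\ge m}2^{-\delta k}\big(G_T+\av{G^p}_{T,k}^{1/p}\big).
\]
For each $k$, bound the supremum over $T\ni x$ by the $\ell^p$ sum and use \eqref{e:hardy}. We get $\|\sup_{T\ni x}N(T)\|_p\lesssim2^{-\delta m}\|D\|_p$, and \eqref{e:many} follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pressure}]
By Lemma \ref{l:osc} and Fatou's lemma, it suffices to prove, uniformly over the level $K$, that
\begin{equation}\label{e:goal}
\|M^\sharp\pi\|_q\lesssim\|\nabla\pi\|_* .
\end{equation}
Fix $K$. We use two large integers $m\le i$, chosen in this order, and put $L=2^m$.

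\smallskip
\emph{Step 1: linearization.} Let $\eta_j=c\,2^{-j(p-1)/(2p)}$, with $c$ such that $\sum_{j\ge0}\eta_j=1/2$. For thin $S$, call $R\in\ch_j(S)$ \emph{heavy} if $a_R^S\ge\eta_j$. By \eqref{e:path},
\begin{equation}\label{e:heavy}
\sum_{R\text{ heavy}}\ell(R)^{n-1}\le C(n,p)\,\tau^{p-1}\ell(S)^{n-1}.
\end{equation}
If $Q\subset S$ lies in no heavy cube, then $z_Q^S\ge1/2$ and $Q$ is not inside an occupied leaf.

So if $\tau_0$ is small, occupied leaves fill at most $\lambda/2$ of any thin box. The unoccupied leaves in $S_K$ form a set $\Omega_K\Subset\Omega$, and Chebyshev's inequality gives $M^\sharp\pi\lesssim\M(\pi\one_{\Omega_K})\in L^q$. We may therefore assume that $\|M^\sharp\pi\|_q=1$. Then $\|H\|_q\lesssim1$.

For $k\in\mathbb Z$, Vitali's lemma gives finitely many disjoint thin boxes $P$ with $\omega(P)>2^k$ and total measure $\gtrsim|\{M^\sharp\pi>2^k\}|$. Give them the weight $d_P=2^{k(q-1)}$. Keeping finitely many $k$, we obtain an indexed family with
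\[
\sum_Pd_P\,\omega(P)|P|\gtrsim1,\qquad D:=\sum_Pd_P\one_P\lesssim(M^\sharp\pi)^{q-1},\qquad\|D\|_p\lesssim1 .
\]
Let $c_S$ be $\ell(S)$ times the sum of $d_P$ over the boxes that have $S$ as one of their one or two cubes. Then $D$ is as in Lemma \ref{l:pot}. If $r>p$ and $\phi_P$ is supported in $P$, then
\begin{equation}\label{e:sum}
\Big\|\sum_Pd_P\phi_P\Big\|_p\lesssim_r\sup_P\av{|\phi_P|^r}_P^{1/r}.
\end{equation}
Indeed, the pairing with $h\ge0$ is at most the right side times $C\int D\,(\M h^{r'})^{1/r'}$, and $r'<q$.

\smallskip
\emph{Step 2: passing to small cubes.} Let $P$ be one of the boxes, made of cubes of side $\ell$. Divide it into small cubes of side $2^{-i}\ell$. A \emph{row} is a maximal string of small cubes in $P$ parallel to an axis. It is \emph{good} if none of its cubes lies in a heavy cube, and the sum of $\kappa(Q)$ over its cubes is at most $2^{-i(n-1)}\ell^{n-p}$.

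By \eqref{e:mass}, the sum of $\kappa(Q)$ over all small cubes that lie in no heavy cube is at most $2^p\tau^{p-1}\ell^{n-p}$. With \eqref{e:heavy}, this shows that the proportion of bad rows in each direction is at most $C(n,p)\tau^{p-1}$. We fix $\tau_0$ so small that this is below $\lambda/(4n)$.

A cube in a good row has $t(Q)\le2^{-i}$. For large $i$ it is thin, and by \eqref{e:acc} the set $A(Q)$ omits at most $\lambda/(8n)$ of it. Let $\mathcal B(P)$ be the family of unions $\Delta=Q\cup Q'$ of consecutive cubes in good rows. It has bounded overlap. With $\epsilon_\Delta=t(Q)^{p-1}+t(Q')^{p-1}$, we have
\begin{equation}\label{e:eps}
\epsilon_\Delta\lesssim2^{-i(p-1)},\qquad\sum_{\Delta\in\mathcal B(P)}\epsilon_\Delta|\Delta|\lesssim2^{-ip}|P| .
\end{equation}
Put $A(\Delta)=A(Q)\cup A(Q')$ and $I(\Delta)=\min_c\int_{A(\Delta)}|\pi-c|$, attained at $c=c_\Delta$. Since $|A(Q)|\ge\frac34|Q|$,
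\begin{equation}\label{e:med}
|\pi_Q-c_\Delta|+|\pi_{Q'}-c_\Delta|\lesssim I(\Delta)/|\Delta| .
\end{equation}
We claim that
\begin{equation}\label{e:rows}
\omega(P)|P|\lesssim2^i\sum_{\Delta\in\mathcal B(P)}I(\Delta).
\end{equation}
Pick $x,y$ independently and uniformly in $P$, and pass from $x$ to $y$ by changing one coordinate at a time. Outside an event of probability $\lambda/2$, all $n$ steps run along good rows, and all their endpoints lie in the sets $A(Q)$. For such a step, compare $\pi$ at each end with the median on its small cube, and compare consecutive medians by \eqref{e:med}. Thus, off the exceptional event, the expectation of $|\pi(x)-\pi(y)|$ is at most $C2^i|P|^{-1}\sum I(\Delta)$. Chebyshev's inequality and Fubini's theorem give \eqref{e:rows}, with $c=\pi(y)$ for a suitable $y$.

\smallskip
\emph{Step 3: a test field for $\Delta=Q\cup Q'$.} By duality there is $\psi$, supported in $A(\Delta)$, with $|\psi|\le1$, $\int\psi=0$ and $\int\pi\psi=I(\Delta)$. Let $s>\max(n,p)$ be an exponent depending only on $n$ and $p$, fixed below. Bogovskii's theorem on a box \cite{B}, \cite[Theorem III.3.1]{G}, and Morrey's inequality give $b\in W^{1,s}_0(\Delta;\R^n)$ with
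\[
\dv b=\psi,\qquad\av{|\nabla b|^s}_\Delta\lesssim1,\qquad|b|\lesssim\ell(Q).
\]

Fix a smooth $\beta:\R\to[0,1]$, equal to one on $[-n,n]$ and supported in $[-2n,2n]$. For a unit vector $\xi$ and a cube $R$ with center $x_R$, write $x-x_R=x_\parallel\xi+x_\perp$ with $x_\perp\perp\xi$, and put
\[
\beta_{R,\xi}(x)=\beta\Big(\frac{x_\parallel}{L\ell(R)}\Big)\beta\Big(\frac{|x_\perp|}{\ell(R)}\Big).
\]
This function equals one on $2R$ and is supported in $R^L$. Let $a_R=a_R^Q$ for $R\subset Q$ and $a_R=a_R^{Q'}$ for $R\subset Q'$. With $d\xi$ the normalized measure on the sphere, define
\[
\varphi_\xi=\min\Big(1,\ \tau^{-1}\sum_{R\subset Q\text{ or }R\subset Q'}a_R\beta_{R,\xi}\Big),\qquad
\Phi=n\int\varphi_\xi\ \xi\otimes\xi\,d\xi .
\]
By \eqref{e:path}, $\varphi_\xi=1$ on the double of each thick subcube of $Q$ or $Q'$. Hence $\Phi$ is the identity matrix on a neighborhood of $\Delta\setminus A(\Delta)$. So $v_\Delta=({\rm Id}-\Phi)b$ belongs to $W^{1,s}$ and is supported in the closure of $A(\Delta)$, a compact subset of $\Omega$.

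We have $|\partial_\xi\beta_{R,\xi}|\lesssim(L\ell(R))^{-1}$. This derivative vanishes unless $|x_\parallel|\approx L\ell(R)$ and $|x_\perp|\lesssim\ell(R)$. For fixed $x$, such directions $\xi$ have measure $O(L^{1-n})$. Since $\dv\Phi=n\int(\partial_\xi\varphi_\xi)\,\xi\,d\xi$, we obtain
\begin{equation}\label{e:Phi}
|\Phi|\lesssim\sum_Ra_R\one_{R^L},\qquad
|\nabla\Phi|+L^n|\dv\Phi|\lesssim\sum_R\frac{a_R}{\ell(R)}\one_{R^L}.
\end{equation}

Put $\gamma=\min(q-1,1/n)$. For $R\in\ch_k(Q)$, \eqref{e:mass} gives $a_R^{p-1}\le2^{kn}\epsilon_\Delta$. As $a_R\le1$, it follows that $a_R\le(2^{kn}\epsilon_\Delta)^\gamma$. By \eqref{e:mass} again, for any $\rho\ge p$,
\[
\sum_{R\in\ch_k(Q)}a_R^\rho|R|\le2^{-kp}\ell(Q)^p\kappa(Q)\max_{R\in\ch_k(Q)}a_R\le2^{-k(p-1)}\epsilon_\Delta^{1+\gamma}|Q| .
\]
The same holds for $Q'$. The balls $R^L$ of one generation have overlap $O(L^n)$, so summing over $k$ in norm gives $\|\Phi\|_\rho^\rho\lesssim_{L,\rho}\epsilon_\Delta^{1+\gamma}|\Delta|$. Take
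\[
r=p+(p-1)\gamma/4,\qquad\rho=r\,\frac{1+\gamma}{1+\gamma/2},
\]
and fix $s$ so large that $1/\rho+1/s\le1/r$. By H\"older's inequality,
\begin{equation}\label{e:low}
\av{(|\Phi||\nabla b|)^r}_\Delta\lesssim_L\epsilon_\Delta^{1+\gamma/2}.
\end{equation}

Now $\psi-\dv v_\Delta$ is supported in $A(\Delta)$ and is bounded by a constant times
\[
E_\Delta=\big(|\Phi||\nabla b|+\ell(Q)|\dv\Phi|\big)\one_\Delta .
\]
On $A(\Delta)$ we have $|\pi-c_\Delta|\le H+CI(\Delta)/|\Delta|$, by \eqref{e:med}. Both $\psi$ and $\dv v_\Delta$ have integral zero. Therefore
\[
I(\Delta)\le\int\pi\dv v_\Delta+C\int HE_\Delta+C\av{E_\Delta}_\Delta\,I(\Delta).
\]
By \eqref{e:one}, \eqref{e:eps}, \eqref{e:Phi} and \eqref{e:low}, the mean $\av{E_\Delta}_\Delta$ tends to zero as $i\to\infty$, uniformly for fixed $L$. So for large $i$,
\begin{equation}\label{e:local}
I(\Delta)\le2\int\pi\dv v_\Delta+C\int HE_\Delta .
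\end{equation}

\smallskip
\emph{Step 4: summation.} Put
\[
u=2^i\sum_Pd_P\sum_{\Delta\in\mathcal B(P)}v_\Delta,\qquad
E=2^i\sum_Pd_P\sum_{\Delta\in\mathcal B(P)}E_\Delta .
\]
The field $u$ has compact support in $\Omega$, so it is an allowed test field after mollification. Step 1, \eqref{e:rows} and \eqref{e:local} give
\begin{equation}\label{e:final}
1\lesssim\|\nabla\pi\|_*\,\|u\|+\|E\|_p .
\end{equation}

Let $Q$ be a cube of a good row, inside the cube $S$ of $P$. Then $2^i\ell(Q)=\ell(S)$, and $a_R^Q=a_R^S/z_Q^S\le2a_R^S$ for $R\subset Q$. Each such $R$ is at least $i$ generations below $S$. By \eqref{e:Phi} and \eqref{e:many}, the terms with $\dv\Phi$ contribute $O(L^{-\delta})$ to $\|E\|_p$.

For the other terms put $\phi_P=2^i\sum_{\Delta\in\mathcal B(P)}|\Phi||\nabla b|\one_\Delta$. By \eqref{e:eps} and \eqref{e:low},
\[
\av{\phi_P^r}_P\lesssim_L2^{ir}\,2^{-ip}\,2^{-i(p-1)\gamma/2}=2^{-i(p-1)\gamma/4}.
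\]
So \eqref{e:sum} gives $\|E\|_p\le CL^{-\delta}+C_L2^{-i(p-1)\gamma/(4r)}$. Choose $m$, and then $i$, depending only on $n,p,\tau$, so that this term is absorbed in \eqref{e:final}.

Finally, $|\nabla v_\Delta|\lesssim|\nabla b|+\ell(Q)|\nabla\Phi|$, and $|v_\Delta|\lesssim\one_\Delta$ when $\mu=1$. Thus \eqref{e:sum}, \eqref{e:Phi} and \eqref{e:many} give $\|u\|\lesssim2^i+L^n$. This proves \eqref{e:goal}.
\end{proof}

\section{Properties of $\widehat J/J$: proof of Theorem \ref{t:prop}}\label{s:prop}

We prove the invariance first, then the volume criterion, and then give the example that shows its sharpness.

\subsection{The quotient is a bi-Lipschitz invariant}
By \eqref{e:goal}, Lemma \ref{l:osc} and Theorem \ref{t:flux},
\begin{equation}\label{e:two}
\|\nabla\pi\|_*\approx\|M^\sharp\pi\|_q\qquad\text{for each threshold }\tau\le\tau_0 .
\end{equation}
The dual of the reflexive space $\widehat J/J$ is $J^\perp/\widehat J^\perp$. As in the proof of Theorem \ref{t:main}, this is the space of $\pi\in L^q_{\rm loc}(\Omega)$ with $\|\nabla\pi\|_*<\infty$, modulo the closure of $L^q$. Composition with $\Psi$ preserves $L^q$ and $L^q_{\rm loc}$. By symmetry, it therefore suffices to show that
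\[
\|\nabla(\pi\circ\Psi)\|_*\lesssim\|\nabla\pi\|_*\qquad\text{for $\pi$ on }\Omega'=\Psi(\Omega).
\]
In this subsection, constants also depend on the bi-Lipschitz constant of $\Psi$.

Write $\pi=\pi_0+\pi_f$ on $\Omega'$, by Theorem \ref{t:pressure} with threshold $\tau_0$. Let $g(x)$ be the supremum of $|df(e)|$ over the edges whose cubes contain $x$. Then $\|g\|_q^q\le2\E(f)$.

On $\Omega$ use a smaller threshold $\tau$. Let $P$ be a thin box for $\Omega$, made of cubes of side $\ell$. Let $P^-$ be a concentric smaller box that omits $\lambda/4$ of its measure. Let $\mathcal Q$ be the family of dyadic cubes of side $2^{-k}\ell$ whose closures meet $\Psi(P^-)$. Here $k$ is fixed, independently of $P$ and $\tau$, so that these closures lie in the interior of $\Psi(P)$. The family $\mathcal Q$ has bounded cardinality and is connected under adjacency.

Let $Q\in\mathcal Q$. Take admissible sequences $a_R$, at a large level, for the cubes of $P$. For $R'\subsetneq Q$, let $a'_{R'}$ be the sum of $a_R$ over those $R$ with $\ell(R)=\ell(R')$ and $\Psi(\overline R)\cap\overline{R'}\ne\emptyset$. Let $a'_Q$ be the sum of all $a_R$ with $\ell(R)\ge\ell(Q)$. This sequence is admissible for $Q$ and $\Omega'$. Bounded overlap gives $\sum(a')^pw\le C\sum a^pw$, so the quantity $t(Q)$ for $\Omega'$ is at most $C\tau$, with $C$ independent of $\tau$.

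Choose $\tau$ small. Then all $Q\in\mathcal Q$ are thin for $\Omega'$. By \eqref{e:acc}, the sets $\Psi^{-1}(Q\setminus A(Q))$ fill at most $\lambda/4$ of $P$. On $A(Q)$ we have $\pi_f=f(Q^*)$. For adjacent $Q,Q'\in\mathcal Q$, \eqref{e:climb} gives $|f(Q^*)-f((Q')^*)|\le\inf_Qg$. Chaining, and applying Chebyshev's inequality to $\pi_0$, we find that
\[
M^\sharp(\pi\circ\Psi)\lesssim\M\big((|\pi_0|+g)\circ\Psi\big).
\]
Now \eqref{e:two} proves part (1).

\subsection{Slow volume growth gives $J=\widehat J$}
Let $\mu=0$ and $|\Omega\cap B(0,r)|\lesssim r^\alpha$ for $r\ge1$. Here constants may depend on $\Omega$. Note that $\alpha<n$, and that a thin cube has $|Q|\le2|Q\cap\Omega|$. So for large $r$, a thin cube with $3Q\cap B(0,2r)\ne\emptyset$ has $\ell(Q)\lesssim r^{\alpha/n}$ and lies in $B(0,3r)$. In particular there is no vertex $\infty$, and the tops of this kind satisfy $\sum|V|\lesssim r^\alpha$.

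For a top $V$, put $I_V=\{|x|:x\in3V\}$. Let $\varrho=C_1r^{(\alpha-1)/(n-1)}$. The intervals $I_V$ that meet $[r,2r)$ and have $\ell(V)>\varrho$ have total length at most $C\varrho^{1-n}r^\alpha$. This is at most $r/2$ if $C_1$ is large. Let $U$ be the rest of $[r,2r)$, and put
\[
\chi_r(V)=|U\cap(|x_V|,\infty)|\,/\,|U|,
\]
where $x_V$ is the center of $V$.

If $e$ joins $V$ to $V'$ and $\ell(V')\le\ell(V)$, then $V'\subset3V$. Hence $|d\chi_r(e)|\le|U\cap I_V|/|U|\lesssim\varrho/r$, and this vanishes unless $I_V$ meets $[r,2r)$. By \eqref{e:deg},
\[
\E(\chi_r)\lesssim(\varrho/r)^qr^\alpha\lesssim1,
\]
because $\alpha=nq/(n-1+q)$.

Let $f$ be bounded and of finite energy. Then $d(f\chi_r)\in\mathfrak D_0$ by \eqref{e:D0}. These gradients are bounded in norm and converge to $df$ on each edge. So they converge weakly, and $df\in\mathfrak D_0$. Any function of finite energy is the limit in energy of its truncations. Thus $\mathfrak D=\mathfrak D_0$, and Theorem \ref{t:main} gives $J=\widehat J$.

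\subsection{The exponent cannot be increased}
We use the classical domain with two outlets; compare \cite{LS,SP}. Let $(np-n+1)^{-1}<\sigma\le1$, and put
\[
g(x_1)=(1+x_1^2)^{\sigma/2},\qquad\Omega=\{(x_1,x'):|x'|<g(x_1)\}.
\]
The volume growth exponent is $1+\sigma(n-1)$, which can be made arbitrarily close to $\alpha$. Take $\psi\in C_0^\infty(\{|x'|<1\})$ with $\int\psi=1$, and put
\[
u=g^{1-n}\,\psi(x'/g)\,\big(1,\ g'x'/g\big).
\]
Then $\dv u=0$ and $|\nabla u|+|u|/g\lesssim g^{-n}$. As $\int g^{n-1-np}\,dx_1<\infty$, cutting off in $x_1$ shows that $u\in\widehat J$. The flux through $\{x_1=0\}$ is a continuous functional on $X$. It vanishes on $J$ and equals one on $u$. So $J\ne\widehat J$.

\section{Periodic setting: uniqueness without regularity}

A periodic medium may have infinitely many cavities and channels in each cell, so the divergence equation on a cell need not be solvable. The network still decides the question. We use the translation argument for the vanishing of reduced $\ell^q$ cohomology \cite[\S8]{Gr}, with a truncation that allows for infinitely many vertices in a cell.

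\begin{theorem}
Let $\mu=1$ and $1<p<\infty$. If the open set $\Omega$ is invariant under a lattice of rank $n$, then $J=\widehat J$.
\end{theorem}

\begin{proof}
By Theorem \ref{t:prop}(1), we may take the lattice to be $\mathbb Z^n$. Thin cubes have side at most one. So there is no vertex $\infty$, and $\mathbb Z^n$ acts freely on the network. By sparseness, the edges have finite total conductance modulo $\mathbb Z^n$.

It suffices to prove that $df\in\mathfrak D_0$ for each $f$ of finite energy supported on one component of the network. Let $\Lambda$ be the stabilizer of that component. Its edges have finite total conductance modulo $\Lambda$.

We claim that $dh\in\mathfrak D_0$ if $h$ is supported on the component, $\E(h)<\infty$, and
\[
N(V):=\|h(V+\cdot)\|_{\ell^q(\Lambda)}<\infty\qquad\text{for every }V.
\]
The radial retraction of $\ell^q(\Lambda)$ onto a ball is $2$-Lipschitz and commutes with translations. So the functions $h\min(1,k/N)$ have bounded energy, and they converge pointwise to $h$ as $k\to\infty$. By weak convergence, we may assume that $N\le k$.

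Now restrict $h$ to finitely many $\Lambda$-orbits of vertices. The gradient of the restriction lies in $\mathfrak D_0$, by \eqref{e:D0}. The energy of the remainder is at most $(2k)^q$ times the conductance, modulo $\Lambda$, of the edges with an end outside these orbits. This tends to zero as the set of orbits increases, and the claim follows.

If $\Lambda$ is trivial, apply the claim to $h=f$. Otherwise apply it to $h=f-f(\cdot+\gamma)$ with $\gamma\in\Lambda$. Here $N(V)<\infty$, because $V$ and $V+\gamma$ are joined by a finite path. Thus $df-d(f(\cdot+\gamma))\in\mathfrak D_0$. The second term tends weakly to zero as $|\gamma|\to\infty$, so $df\in\mathfrak D_0$. Theorem \ref{t:main} completes the proof.
\end{proof}

\begin{thebibliography}{DMRT}

\bibitem[ARSW]{ARSW} N. Arcozzi, R. Rochberg, E. T. Sawyer and B. D. Wick, \emph{Potential theory on trees, graphs and Ahlfors-regular metric spaces}, arXiv:1010.4788.

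\bibitem[B]{B} M. E. Bogovskii, \emph{Solution of the first boundary value problem for the equation of continuity of an incompressible medium}, Soviet Math. Dokl. \textbf{20} (1979), 1094--1098.

\bibitem[DW]{DW} G. Del Nin and B. Wu, \emph{Approximation of divergence-free vector fields vanishing on rough planar sets}, arXiv:2409.09880.

\bibitem[DMRT]{DMRT} R. Dur\'an, M. A. Muschietti, E. Russ and P. Tchamitchian, \emph{Divergence operator and Poincar\'e inequalities on arbitrary bounded domains}, Complex Var. Elliptic Equ. \textbf{55} (2010), 795--816.

\bibitem[G]{G} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem[Gr]{Gr} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[H]{H} J. G. Heywood, \emph{On uniqueness questions in the theory of viscous flow}, Acta Math. \textbf{136} (1976), 61--102.

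\bibitem[JKK]{JKK} R. Jiang, A. Kauranen and P. Koskela, \emph{Solvability of the divergence equation implies John via Poincar\'e inequality}, arXiv:1307.1340.

\bibitem[KP]{KP} L. V. Kapitanskii and K. I. Pileckas, \emph{Spaces of solenoidal vector fields and boundary value problems for the Navier--Stokes equations in domains with noncompact boundaries}, Trudy Mat. Inst. Steklov. \textbf{159} (1983), 5--36.

\bibitem[LS]{LS} O. A. Ladyzhenskaya and V. A. Solonnikov, \emph{Some problems of vector analysis and generalized formulations of boundary-value problems for the Navier--Stokes equations}, Zap. Nauchn. Sem. LOMI \textbf{59} (1976), 81--116.

\bibitem[L]{L} A. K. Lerner, \emph{A pointwise estimate for the local sharp maximal function with applications to singular integrals}, Bull. Lond. Math. Soc. \textbf{42} (2010), 843--856.

\bibitem[MB]{MB} V. N. Maslennikova and M. E. Bogovskii, \emph{On the approximation of solenoidal and potential vector fields}, Equadiff 5, Teubner, 1982, 241--255.

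\bibitem[So]{So} P. M. Soardi, \emph{Potential Theory on Infinite Networks}, Lecture Notes in Math. 1590, Springer, 1994.

\bibitem[SP]{SP} V. A. Solonnikov and K. I. Pileckas, \emph{Certain spaces of solenoidal vectors and the solvability of the boundary problem for the Navier--Stokes system of equations in domains with noncompact boundaries}, Zap. Nauchn. Sem. LOMI \textbf{73} (1977), 136--151.

\bibitem[St]{St} J.-O. Str\"omberg, \emph{Bounded mean oscillation with Orlicz norms and duality of Hardy spaces}, Indiana Univ. Math. J. \textbf{28} (1979), 511--544.

\end{thebibliography}

\end{document}
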